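\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}[1]{\widetilde{#1}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
                      {\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
                       {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
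\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\arraystretch}{1.3}

\begin{document}
\title{On solving the sextic by trinomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use valuations of mixed characteristic to study twists of the
higher degree analogues of Bring's curve. We deduce that the general
sextic cannot be put in trinomial form by a Tschirnhaus transformation,
whatever radicals and quintic irrationalities are allowed in the
coefficients. More generally the sextic is not solved by any
superposition of these irrationalities, roots of trinomial sextics, and
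the algebraic function attached to Wiman's curve. We also show that
there is no Bring--Jerrard form in degrees $7$, $8$, $9$, $10$, and in
infinitely many other degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a monic polynomial of degree $n$ over a field $F$. A
{\em Tschirnhaus transform} of $f$ over $F$ is the characteristic
polynomial of an element of $F[X]/(f)$ that does not belong to $F$.
Bring, and later Jerrard, proved that the general quintic has a
transform of the shape $X^5 + aX + b$, provided some radicals are first
adjoined to its field of coefficients. The quintic can therefore be
solved using radicals and a single algebraic function of one variable.

It is an old question whether the sextic can likewise be reduced to
$X^6 + aX + b$, using auxiliary equations of smaller degree. Jerrard
believed that it could. Hamilton \cite{Ham} showed in 1836 that
Jerrard's process breaks down here, and that it removes four
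terms only from degree $11$ onwards. This bound was lowered bySylvester \cite{Syl} and, with a wider class of auxiliary equations, by
Hilbert \cite{Hil}; see \cite{Wol} for the history. None of this work
excludes the possibility that some other process succeeds for the
sextic. Hilbert \cite{Hil} conjectured much more, namely that the
sextic is not solved by any superposition of algebraic functions of one
variable. This is now phrased in terms of resolvent degree \cite{Bra},
\cite{FW}.

The impossibility theorems known to us in this direction restrict the
auxiliary operations. Buhler and Reichstein \cite{BR} showed that the
sextic needs three parameters if no irrationalities are allowed.
Khovanskii \cite{Kho} and Lin \cite{Lin} treated superpositions in which
division is forbidden. Under such restrictions even the quintic needs
more than one parameter. The difficulties caused by accessory
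irrationalities are discussed in \cite{FKW}. Galois groups by themselves
give no obstruction, since $X^6 + aX + b$ already has group $S_6$.

We answer the question about the sextic in the negative. In fact we
prove Hilbert's conjecture for superpositions, of any length, formed
from the classical functions of one variable: radicals, roots of
quintics, solutions of elliptic modular equations, roots of trinomial
sextics, and the function attached to Wiman's curve. We do not prove the
conjecture for arbitrary algebraic functions. We also rule out the form
$X^n + aX + b$ for infinitely many $n$. The first degree that we cannot
treat is $n=11$.

The proof combines two ideas from the literature.
\begin{itemize}
\item P\'al \cite{Pal} constructed curves without solvable points by
arranging that a non-solvable Galois group permutes the components of a
degenerate fibre. Our curves have no moduli, so we degenerate them by
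reducing modulo a prime, even though the problem is posed over $\C$.
\item Certain trinomials have unusually small Galois groups in positive
characteristic. This was studied extensively by Abhyankar \cite{Ab1},
\cite{Ab2}. We reprove the little that we need.
\end{itemize}
The effect of positive characteristic on resolvent degree itself is
studied by Edens and Reichstein \cite{ER}.

Our results are stated in Section~\ref{sec:results}. The method is set
up in Section~\ref{sec:val} and applied to trinomial sextics in
Section~\ref{sec:six}. Section~\ref{sec:higher} treats higher degrees,
Section~\ref{sec:wiman} treats Wiman's curve, and
Section~\ref{sec:general} treats functions with very general
coefficients and completes the proofs. We end with two examples.

\subsection{Some curves and their twists}
\label{sec:curves}

For $n \ge 5$ let $B(n) \subset \PP^{n-1}$ be the curve
\[ x_1^j + x_2^j + \ldots + x_n^j = 0 \qquad (1 \le j \le n-2). \]
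It has an action of $S_n$, and $B(5)$ is Bring's curve. If $f \in F[X]$
is separable of degree $n$, with $F$ of characteristic $0$, then the
Galois action on its roots defines a twist $B_f$ of $B(n)$. Writing
$L = F[X]/(f)$ we have
\[ B_f = \{ \Tr(y) = \Tr(y^2) = \ldots = \Tr(y^{n-2}) = 0 \}
   \subset \PP(L). \]
By Newton's identities, $B_f(F)$ is non-empty if and only if $f$ has a
Tschirnhaus transform $X^n + aX + b$ over $F$.

A second curve is associated with the sextic. Let
$\Gamma \subset \SL_3(\C)$ be the Valentiner group \cite{Wim}. It is
perfect, its centre is the group of scalar matrices of order dividing
$3$, and the quotient by the centre is $A_6$. It has an invariant
$\Phi$ of degree $6$, unique up to scaling. {\em Wiman's curve} is
$W = \{ \Phi = 0 \} \subset \PP^2$. It is smooth, and we write
$j : W \to \PP^1$ for its quotient by $A_6$. The inverse of $j$ is an
algebraic function of one variable with monodromy group $A_6$. It is the
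counterpart for the sextic of the icosahedral function in Klein's
solution of the quintic.

\subsection{Statement of results}
\label{sec:results}

Let $n \ge 5$ and $K = \C(a_1, \ldots, a_n)$, where the $a_i$ are
indeterminates. The {\em general polynomial} of degree $n$ is
\[ f_n = X^n + a_1 X^{n-1} + \ldots + a_n. \]
A {\em tower} is a chain $K = F_0 \subset F_1 \subset \ldots \subset F_r$
of subfields of $\Kbar$, in which each step $F_{i+1}/F_i$ is a finite
Galois extension. We call $F_r$ the {\em top} of the tower.

\begin{Definition}
\label{def:steps}
A step $M/F$ is
\begin{enumerate}
\item {\em elementary} if $A_n$ is not a subquotient of $\Gal(M/F)$,
\item {\em a Wiman step} if $M = F(P)$ for some $P \in W(\Kbar)$ with
$j(P) \in \PP^1(F)$.
\end{enumerate}
\end{Definition}

Adjoining a radical is an elementary step, and so is adjoining the roots
of a polynomial of degree less than $n$. If $n \ge 6$ then so is
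adjoining the $N$-torsion of an elliptic curve, since a non-abelian
simple subquotient of $\GL_2(\Z/N\Z)$ is $\PSL_2(\F_\ell)$ for some
prime $\ell \ge 5$.

We can also allow any finite set of very general algebraic functions.
Fix a finite set $\CP$ of polynomials
\begin{equation}
\label{eqn:P}
P = \sum_{i=0}^{e} Q_i(T_1, \ldots, T_m)\, Y^i
   \in \C[T_1, \ldots, T_m, Y], \qquad m \le n-2,
\end{equation}
where each $Q_i$ involves all monomials of total degree at most some
$\delta \ge 1$, and no others. The integers $e$, $m$, $\delta$ may
depend on $P$. We require that the coefficients of all the members of
$\CP$, taken together, are algebraically independent over $\Q$. A
{\em $\CP$-step} is the splitting field over $F$ of a non-zero
polynomial $P(t,Y)$ with $P \in \CP$ and $t \in F^m$. The set $\CP$ may
be empty.

\begin{Theorem}
\label{thm:six}
Let $n=6$. Suppose that each step in a tower is elementary, a Wiman
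step, a $\CP$-step, or the splitting field of a trinomial
\[ X^6 + a X^m + b \qquad (1 \le m \le 5). \]
Then the Galois group of $f_6$ over the top of the tower contains
$A_6$. In particular the tower contains no root of $f_6$.
\end{Theorem}

Here and below the coefficients of the polynomial defining a step $M/F$
are arbitrary elements of $F$.

\begin{Theorem}
\label{thm:higher}
Fix $n$ and one of the following shapes of polynomial.
\begin{enumerate}
\item $n = (q^d-1)/(q-1) \ge 6$, with $q$ a power of a prime $p$ and
$d \ge 2$, and
\[ g = X^n + \sum_{i=0}^{d-1} b_i X^{(q^i-1)/(q-1)}. \]
\item $n = p^k$, with $p$ an odd prime and $k \ge 2$, and
$g = X^n + b_1 X + b_0$.
\item $n = p^k$, with $p=2$ and $k \ge 3$, and
$g = X^n + b_2 X^2 + b_1 X + b_0$.
\end{enumerate}
Suppose that each step in a tower is elementary, a $\CP$-step, or the
splitting field of a polynomial of this shape. Then the Galois group of
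$f_n$ over the top of the tower contains $A_n$.
\end{Theorem}

\begin{Corollary}
\label{cor:tsch}
Let $F$ be the top of a tower of elementary steps.
\begin{enumerate}
\item If $n=6$ then every Tschirnhaus transform of $f_6$ over $F$ has
at least four non-zero terms.
\item If $n$ is as in Theorem~\ref{thm:higher} then no Tschirnhaus
transform of $f_n$ over $F$ has the shape given there. In particular
$B_{f_n}(F) = \emptyset$.
\end{enumerate}
\end{Corollary}

Bring's method puts the sextic in the form $X^6 + aX^2 + bX + c$. So the
number of terms that can be removed from the sextic is exactly three.
Part (ii) applies to all $n$ with $6 \le n \le 33$, except for
$11$, $19$, $22$, $23$ and $29$. In the smallest degrees it excludes the
following normal forms, where $p$ is the prime used in the proof.
\[ \begin{array}{c|c|l}
n & p & \text{excluded form} \\ \hline
7 & 2 & X^7 + aX^3 + bX + c \\
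8 & 2 & X^8 + aX^2 + bX + c \\
9 & 2 & X^9 + aX + b \\
10 & 3 & X^{10} + aX + b
\end{array} \]
For instance the quadratic term cannot be removed from the normal form
$X^7 + aX^3 + bX^2 + cX + 1$ of Hilbert's 13th problem.

\subsection{Preliminaries on valuations}
\label{sec:val}

Valuations are additive and real valued. Such a valuation extends to any
larger field: one takes the Gauss extension with respect to a
transcendence basis, and then extends to an algebraic extension.

Let $p$ be a prime and $v$ a valuation on $\C$ with $v(p) = 1$. Let
$\OO \subset \C$ be its valuation ring. The residue field $\kappa$ is
algebraically closed, and so contains $\Fbar_p$. We give $K$ the Gauss
extension of $v$ with respect to $a_1, \ldots, a_n$. Thus the $a_i$ are
units, and their residues are algebraically independent generators for
the residue field of $K$ over $\kappa$. We then fix an extension of $v$
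to $\Kbar$. Reduction is denoted by a tilde.

For $K \subset F \subset \Kbar$ the decomposition group is
\[ D_F = \{ \sigma \in \Gal(\Kbar/F) : v \circ \sigma = v \}. \]
Each $\sigma \in D_F$ induces an automorphism $\red{\sigma}$ of the
residue field of $\Kbar$, fixing $\kappa$ pointwise. Every automorphism
over the residue field of $F$ arises in this way
\cite[Chapter II, (9.9)]{Neu}. If $M/F$ is a finite Galois extension
then $D_M$ is normal in $D_F$, and $D(M/F) = D_F/D_M$ is a subgroup of
$\Gal(M/F)$.

\begin{Definition}
A step $M/F$ is {\em $v$-small} if $A_n$ is not a composition factor of
$D(M/F)$.
\end{Definition}

Elementary steps are $v$-small for every $v$. By the next lemma, our
task is to find one valuation for which the other permitted steps are
$v$-small as well.

\begin{Lemma}
\label{lem:tower}
If all the steps in a tower are $v$-small then the Galois group of $f_n$
over the top of the tower contains $A_n$.
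\end{Lemma}
\begin{Proof}
Let $\rho : \Gal(\Kbar/K) \to S_n$ describe the action on the roots of
$f_n$. The reduction of $f_n$ is the general polynomial over $\kappa$.
It is separable with Galois group $S_n$. So the roots of $f_n$ have
distinct residues, and $\rho(D_K) = S_n$.

Suppose that $\rho(D_F) \supset A_n$ and that $M/F$ is $v$-small. The
group $\rho(D_M)$ is normal in $\rho(D_F)$. Since $n \ge 5$ it is either
trivial or contains $A_n$. If it were trivial then $\rho(D_F)$ would be
a quotient of $D(M/F)$, contrary to hypothesis. The lemma follows by
induction on the length of the tower.
\end{Proof}

\begin{Lemma}
\label{lem:roots}
Let $M/F$ be the splitting field of a monic polynomial $g$ of degree
$n$, and suppose that $M/F$ is not $v$-small. Then the roots
$x_1, \ldots, x_n$ of $g$ are distinct, and $D_F$ induces all even
permutations of them. Put $\pi = x_1 - x_2$.
\begin{enumerate}
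\item We have $v(x_i - x_j) = v(\pi)$ for all $i \ne j$.
\item Let either $c = x_1$, or $c = 0$ and $v(x_1) \ge v(\pi)$. Then the
elements $y_i = (x_i - c)/\pi$ are integral and have distinct residues.
\item Let $H \in \Fbar_p[Y_1, \ldots, Y_s]$ be homogeneous, with
$s \le n-2$. If $c \ne 0$, assume also that $H$ is invariant under
simultaneous translation of its variables. If $H$ vanishes at some
$s$-tuple of distinct elements of
$\{ \red{y}_1, \ldots, \red{y}_n \}$, then it vanishes at all such
$s$-tuples.
\end{enumerate}
\end{Lemma}
\begin{Proof}
The group $D(M/F)$ acts faithfully on the set of roots and has order at
least $n!/2$. So there are $n$ roots, and the group contains $A_n$. It
is therefore $(n-2)$-transitive. Since it preserves $v$ we obtain (i),
and (ii) follows.

Let $\sigma \in D_F$, and write $\sigma(x_i) = x_{\sigma(i)}$. Then
\[ \sigma(y_i) = u \, y_{\sigma(i)} + w, \qquad \text{where} \quad
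   u = \frac{\pi}{\sigma(\pi)} \quad \text{and} \quad
   w = \frac{c - \sigma(c)}{\sigma(\pi)}. \]
By (i), $u$ is a unit and $w$ is integral. If $c=0$ then $w=0$. Applying
$\red{\sigma}$ to a relation
$H(\red{y}_{i_1}, \ldots, \red{y}_{i_s}) = 0$ therefore gives
$H(\red{y}_{\sigma(i_1)}, \ldots, \red{y}_{\sigma(i_s)}) = 0$.
Since $D_F$ is $s$-transitive this proves (iii).
\end{Proof}

\subsection{The basic case: trinomial sextics}
\label{sec:six}

\begin{Proposition}
\label{prop:six}
Let $n=6$ and $p=2$. The splitting field $M/F$ of any trinomial
$g = X^6 + aX^m + b$, with $1 \le m \le 5$, is $v$-small.
\end{Proposition}
\begin{Proof}
Suppose not, and use the notation of Lemma~\ref{lem:roots}. The Galois
group of $g$ contains $A_6$, so $b \ne 0$. It is not solvable, so
$m \ne 2,3,4$. If $m=5$ we replace the roots by their reciprocals. We
may therefore assume that $m=1$.

Write $e_1, e_2, \ldots$ for the elementary symmetric functions, and put
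$z_i = x_i - x_1$ for $1 \le i \le 6$. The coefficient of $X^4$ in $g$
is
\[ 0 = e_2(x_1, \ldots, x_6) = 15 x_1^2 + 5 x_1 e_1(z) + e_2(z). \]
We have $v(z_i) \ge v(\pi)$ and $v(15) = 0$. If $v(x_1) < v(\pi)$ then
the first term on the right has smaller valuation than the other two,
which is impossible. So we may take $c=0$. The $\red{y}_i$ are then six
distinct roots of a polynomial $Y^6 + \alpha Y + \beta$ in
characteristic~$2$.

The second divided difference of this polynomial vanishes at any three
distinct roots. It equals the complete homogeneous symmetric polynomial
\[ h_4(Y_1,Y_2,Y_3) = e_1^4 - 3 e_1^2 e_2 + e_2^2 + 2 e_1 e_3, \]
where the $e_i$ now refer to $Y_1,Y_2,Y_3$. In characteristic $2$ we have
\[ h_4 = (e_2 + \omega e_1^2)(e_2 + \omega^2 e_1^2) \]
with $\omega \in \F_4$ a primitive cube root of unity. One of these two
factors, say $H$, vanishes at $(\red{y}_1, \red{y}_2, \red{y}_3)$. By
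Lemma~\ref{lem:roots}(iii) the polynomial $H(\red{y}_1, \red{y}_2, Y)$
has the four roots $\red{y}_3, \ldots, \red{y}_6$. But it is a quadratic
with leading coefficient $\omega$ or $\omega^2$. This is a contradiction.
\end{Proof}

Lemma~\ref{lem:tower} and Proposition~\ref{prop:six} are all that is
needed for Corollary~\ref{cor:tsch}(i).

\section{Polynomials of higher degree}
\label{sec:higher}

We show that the polynomials in Theorem~\ref{thm:higher} define
$v$-small steps, where $v$ lies above the prime $p$ in that theorem. As
before we find a relation that holds among some of the reduced roots,
but cannot hold among all of them.

\subsection{The case $n = (q^d-1)/(q-1)$}

\begin{Proposition}
\label{prop:proj}
The splitting field of a polynomial $g$ as in
Theorem~\ref{thm:higher}(i) is $v$-small.
\end{Proposition}
\begin{Proof}
Suppose not, and use the notation of Lemma~\ref{lem:roots}. The
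coefficient of $X^{n-1}$ in $g$ is zero, so
$n x_1 = \sum_i (x_1 - x_i)$. Since $n \equiv 1 \pmod{p}$ we have
$v(x_1) \ge v(\pi)$, and we take $c=0$. The $\red{y}_i$ are the roots of
a separable polynomial
\[ h(Y) = Y^n + \sum_{i=0}^{d-1} \beta_i Y^{(q^i-1)/(q-1)}. \]
If $\beta_0$ were zero then $h(Y)/Y$ would be a non-constant polynomial
in $Y^q$, and so would have repeated roots. Hence $\beta_0 \ne 0$.

Case $d=2$. Every root $y$ of $h$ satisfies
$y^q = -(\beta_1 y + \beta_0)/y$. So the $q$th power map acts on the
roots as a M\"obius transformation. The cross ratio $\lambda$ of
$\red{y}_1, \ldots, \red{y}_4$ therefore satisfies
$\lambda^q = \lambda$. In other words
\[ H = (Y_1 - Y_3)(Y_2 - Y_4) - \lambda (Y_1 - Y_4)(Y_2 - Y_3) \]
vanishes at $(\red{y}_1, \ldots, \red{y}_4)$ for some
$\lambda \in \F_q$. Since $n \ge 6$, Lemma~\ref{lem:roots}(iii) applies
with $s=4$. It shows that $H(\red{y}_1, \red{y}_2, \red{y}_3, Y)$ has at
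least $n-3 \ge 3$ roots. This polynomial has degree at most $1$ and does
not vanish at $Y = \red{y}_1$, which is a contradiction.

Case $d \ge 3$. The polynomial
\[ Z \, h(Z^{q-1}) = Z^{q^d} + \sum_{i=0}^{d-1} \beta_i Z^{q^i} \]
is separable and $\F_q$-linear. So its roots form an $\F_q$-vector space
of dimension $d$. Choose independent roots $z_1, z_2$ and put
$z_3 = z_1 + z_2$. Then the $z_i^{q-1}$ are three distinct roots of $h$.
The three vectors $(z_i, z_i^q, z_i^{q^2})$ are linearly dependent.
Dividing the $i$th of them by $z_i$, we see that the homogeneous
polynomial
\[ H = \det \begin{pmatrix} 1 & Y_1 & Y_1^{q+1} \\ 1 & Y_2 & Y_2^{q+1} \\
   1 & Y_3 & Y_3^{q+1} \end{pmatrix} \]
vanishes at these three roots of $h$. By Lemma~\ref{lem:roots}(iii),
$H(\red{y}_1, \red{y}_2, Y)$ vanishes at $\red{y}_3, \ldots, \red{y}_n$.
It also vanishes at $\red{y}_1$ and $\red{y}_2$. Its degree is exactly
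$q+1$, which is less than $n$. This is again a contradiction.
\end{Proof}

\begin{Remark}
For $q=4$ and $d=2$ the proof fails because $A_5$ is not
$4$-transitive. Indeed $\PGL_2(\F_4)$ is the whole of $A_5$. This is how
the quintic escapes the argument, as it must by Bring's theorem.
\end{Remark}

\subsection{The case $n = p^k$}

Now $p$ divides $n$, and the roots may be closer to each other than they
are to $0$. We therefore expand about one of them.

\begin{Proposition}
\label{prop:aff}
The splitting field of a polynomial $g$ as in
Theorem~\ref{thm:higher}(ii) or (iii) is $v$-small.
\end{Proposition}
\begin{Proof}
Suppose not, and apply Lemma~\ref{lem:roots} with $c = x_1$. Put $m=1$
if $p$ is odd and $m=2$ if $p=2$. In both cases $m < n/p$. The $y_i$ are
the roots of
\[ \pi^{-n} g(x_1 + \pi Y) = \sum_{i=0}^n c_i Y^i. \]
The $c_i$ are integral, and writing $\gamma = x_1/\pi$ we have
\[ c_i = \binom{n}{i} \gamma^{n-i} \qquad (m < i \le n). \]
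We claim that $v(c_i) > 0$ whenever $m < i < n$ and $i \ne n/p$.

Recall that $v \bigl( \binom{n}{i} \bigr) = k - v(i) \ge 1$ for
$0 < i < n$. This proves the claim if $v(\gamma) \ge 0$, so suppose that
$v(\gamma) < 0$. Since $c_{n/p}$ is integral,
\begin{equation}
\label{eqn:gamma}
1 + (n - n/p) \, v(\gamma) \ge 0.
\end{equation}
If $v(i) = k-1$ then $i > n/p$, and $v(c_i) = 1 + (n-i) v(\gamma)$ is
positive by~(\ref{eqn:gamma}). Otherwise~(\ref{eqn:gamma}) gives
\[ v(c_i) \ge 2 + (n-i) v(\gamma) > 2 + n \, v(\gamma)
   \ge 2 - \frac{p}{p-1} \ge 0. \]
This proves the claim.

Since $c_0 = 0$, the only exponents occurring in
$\sum \red{c}_i Y^i$ are powers of $p$. So the $\red{y}_i$ form an
$\F_p$-vector space, of dimension $k \ge 2$. If $u$ and $w$ are
independent elements of this space then $H = Y_1 - Y_2 - Y_3 + Y_4$
vanishes at $(0,u,w,u+w)$. The polynomial $H$ is translation invariant.
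Lemma~\ref{lem:roots}(iii) now shows that $\red{y}_4$ and $\red{y}_5$
both equal $\red{y}_2 + \red{y}_3 - \red{y}_1$, which is a contradiction.
\end{Proof}

\section{Wiman's curve}
\label{sec:wiman}

In this section $n=6$ and $p=2$.

\subsection{Reduction modulo $2$}

The $\OO$-module spanned by the $\Gamma$-translates of a basis of $\C^3$
is finitely generated and torsion-free. Since $\OO$ is a valuation ring
it is free. So we may choose co-ordinates in which
$\Gamma \subset \SL_3(\OO)$. We scale $\Phi$ so that it has coefficients
in $\OO$ and non-zero reduction. Then $\red{\Phi}$ is a
$\Gamma$-invariant sextic over $\kappa$.

\begin{Lemma}
\label{lem:lines}
The curve $\{ \red{\Phi} = 0 \} \subset \PP^2_\kappa$ is a union of six
lines. They are permuted transitively by $A_6$ and have no common point.
\end{Lemma}
\begin{Proof}
First we note that $\Gamma$ fixes no point or line in $\PP^2_\kappa$.
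Indeed the determinant of its action on an invariant subspace of
$\kappa^3$ of dimension $1$ or $2$ would be a character that is
non-trivial on the centre, whereas $\Gamma$ is perfect.

The group $A_6$ has two conjugacy classes of subgroups isomorphic to
$A_5$, and these subgroups are maximal. They lift to $\Gamma$, since
$H^2(A_5, \Z/3\Z) = 0$. Let $H_1, H_2 \subset \Gamma$ be lifts, one from
each class. By Sylow's theorem we may assume that they share an element
$\tau$ of order $5$.

In characteristic $2$ the irreducible representations of
$A_5 \cong \SL_2(\F_4)$ are the trivial one, the natural $2$-dimensional
one and its Frobenius twist, and one of dimension $4$. Some eigenvalue
of $\tau$ on $\C^3$ is a primitive fifth root of unity, and it remains
so after reduction. Therefore each $H_i$ has composition factors of
dimensions $2$ and $1$ on $\kappa^3$. It follows that the subspace fixed
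by $\tau$ is $1$-dimensional. If both $H_1$ and $H_2$ had a trivial
submodule then both would fix this subspace. Since their images generate
$A_6$, this would give a point fixed by $\Gamma$. So one of the $H_i$
has an irreducible submodule of dimension $2$. This defines a line
$\ell \subset \PP^2_\kappa$ on which it acts as $\SL_2(\F_4)$.

The orbits of $\SL_2(\F_4)$ on $\PP^1(\kappa)$ are $\PP^1(\F_4)$, of
size $5$, its complement in $\PP^1(\F_{16})$, of size $12$, and free
orbits, of size $60$. So $\ell$ has no invariant effective divisor of
degree $6$. Hence $\red{\Phi}$ vanishes on $\ell$, and on all its
translates. The stabiliser of $\ell$ in $A_6$ is a proper subgroup
containing $A_5$, so there are exactly six translates. A common point
of these lines would be fixed by $\Gamma$.
\end{Proof}

\subsection{Decomposition groups}

\begin{Proposition}
\label{prop:wiman}
Every Wiman step is $v$-small.
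\end{Proposition}
\begin{Proof}
Let $M = F(P)$ with $j(P) \in \PP^1(F)$. The conjugates of $P$ over $F$
belong to its $A_6$-orbit, which has at most $360$ points, all defined
over $M$. Suppose that $M/F$ is not $v$-small. Then
$|D(M/F)| \ge 360$, and only the identity element of $D(M/F)$ fixes
$P$. So for each $\gamma \in A_6$ there exists $\sigma \in D_F$ with
$\sigma(P) = \gamma P$. Reducing gives
$\red{\sigma}(\red{P}) = \gamma \red{P}$.

By Lemma~\ref{lem:lines} the point $\red{P}$ lies on one of the six
lines, say $\ell$. Since $\ell$ is defined over $\kappa$ it also
contains every $\red{\sigma}(\red{P})$. So $\red{P}$ lies on
$\gamma^{-1} \ell$ for all $\gamma \in A_6$. This contradicts the fact
that the six lines have no common point.
\end{Proof}

\section{Superpositions}
\label{sec:general}

\subsection{Very general functions}

So far $v$ has been any valuation on $\C$ above the appropriate prime.
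We use the remaining freedom to deal with the set $\CP$.

\begin{Proposition}
\label{prop:general}
Let $n \ge 5$ and let $p$ be any prime. There is a valuation $v$ on $\C$
with $v(p) = 1$ for which every $\CP$-step is $v$-small.
\end{Proposition}
\begin{Proof}
For $P \in \CP$ as in~(\ref{eqn:P}), let $R_i(T_0, \ldots, T_m)$ be the
form of degree $\delta$ obtained by homogenising $p^{-i^2} Q_i$. The
coefficients of all these forms are algebraically independent over
$\Q$. We take the Gauss extension of the $p$-adic valuation with respect
to them, and extend it to $\C$. The coefficients of the reductions
$\red{R}_i$ are then algebraically independent over $\F_p$. So any $m+1$
of the forms $\red{R}_i$ attached to a given $P$ have non-zero
resultant, and hence have no common zero in $\PP^m$.

Let $t \in F^m$. Write $(1,t_1, \ldots, t_m) = \lambda \theta$, where
$\lambda \in F^\times$ and $\theta$ is an integral vector with
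non-zero reduction. Then
\[ v(Q_i(t)) = \delta \, v(\lambda) + i^2 + \eps_i, \qquad
   \text{where} \quad \eps_i = v(R_i(\theta)) \in [0,\infty]. \]
By the last paragraph $\eps_i > 0$ for at most $m$ values of $i$. The
function $i \mapsto i^2$ is strictly convex. So each $i$ with
$\eps_i = 0$ gives a vertex of the Newton polygon of $P(t,Y)$, and each
side of the polygon has horizontal length at most $m+1$. Thus at most
$m+1$ non-zero roots of $P(t,Y)$ have any given valuation. It follows
that $D(M/F)$ embeds in a product of copies of $S_{m+1}$. Since
$m + 1 < n$ it does not have $A_n$ as a composition factor.
\end{Proof}

\begin{Remark}
Proposition~\ref{prop:general} allows functions of $n-2$ variables,
although by Bring's method suitable functions of $n-4$ variables solve
$f_n$. So it shows that the functions that solve $f_n$ must be special.
It does not give a lower bound on resolvent degree.
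\end{Remark}

\subsection{Completion of the proofs} \mbox{}

\medskip

\begin{ProofOf}{Theorem~\ref{thm:six}}
Take $p=2$ and choose $v$ by Proposition~\ref{prop:general}. Elementary
steps are $v$-small by definition. The other steps are $v$-small by
Propositions~\ref{prop:six}, \ref{prop:wiman} and~\ref{prop:general}.
Now apply Lemma~\ref{lem:tower}.
\end{ProofOf}

\begin{ProofOf}{Theorem~\ref{thm:higher}}
Take $p$ as in the statement and choose $v$ by
Proposition~\ref{prop:general}. All the steps are $v$-small, by that
proposition and Propositions~\ref{prop:proj} and~\ref{prop:aff}. Again
apply Lemma~\ref{lem:tower}.
\end{ProofOf}

\begin{ProofOf}{Corollary~\ref{cor:tsch}}
The Galois group of $f_n$ over $F$ contains $A_n$, and so is primitive.
If $x$ is a root of $f_n$ then $F[X]/(f_n) \cong F(x)$, and every
$y \in F(x) \setminus F$ generates this field over $F$. So any
Tschirnhaus transform $g$ is irreducible, and its splitting field
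contains $x$. In particular $g$ has non-zero constant term. If $g$ had
one of the excluded shapes then we could add its splitting field to the
tower as a further step. This would contradict Theorem~\ref{thm:six} or
Theorem~\ref{thm:higher}. Finally, each shape in
Theorem~\ref{thm:higher} includes $X^n + aX + b$, so $B_{f_n}(F)$ is
empty.
\end{ProofOf}

\section{Examples}
\label{sec:ex}

The only property of $f_n$ used in Lemma~\ref{lem:tower} is that its
reduction is separable, with Galois group containing $A_n$. Our theorems
therefore also hold for any monic polynomial in $\Z[t][X]$ of degree $n$
whose reduction has this property over $\kappa(t)$. In that case the
towers start at $K = \C(t)$.

\begin{Example}
Let $f = X^6 + X^5 + X^3 - t$ and $p=2$. The reduction is irreducible
and separable. At $t=0$ it factors as $X^3(X^3 + X^2 + 1)$, so its
Galois group contains a $3$-cycle. If the group were imprimitive then by
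L\"uroth's theorem $X^6 + X^5 + X^3$ would be a composite of polynomials
of degrees $2$ and $3$ over $\kappa$. We may take these to be monic
without constant term. It is not of the form $h^2 + \gamma h$ with $h$
cubic, since it has a term $X^5$. If $h = X^2 + \alpha X$ then
\[ h^3 + \beta h^2 + \gamma h = X^6 + \alpha X^5 + (\alpha^2 + \beta) X^4
   + \alpha^3 X^3 + (\alpha^2 \beta + \gamma) X^2 + \alpha \gamma X. \]
Comparing coefficients of $X^5$, $X^4$ and $X$ gives
$\alpha = \beta = 1$ and $\gamma = 0$, and then the coefficient of $X^2$
is wrong. So the group is primitive, and by Jordan's theorem it contains
$A_6$.

Thus the algebraic function defined by $X^6 + X^5 + X^3 = t$ is not a
superposition of the functions in Theorem~\ref{thm:six}, although it is
itself a function of one variable.
\end{Example}

The next example shows a limit of the method.

\begin{Example}
Let $f = X^7 + t X^2 + 1$. For every prime $p$ the reduction is
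irreducible and separable. Its Newton polygon at $t = \infty$ has a side
whose slope has denominator $5$. So its Galois group is a transitive
subgroup of $S_7$ of order divisible by $5$, and therefore contains
$A_7$.

Taking $p=2$ we see that $f$ cannot be solved by radicals, equations of
degree at most $6$, and equations $X^7 + aX^3 + bX + c = 0$. On the
other hand the splitting field of $f$ over $\C(t)$ is not $v$-small for
any choice of $v$ on $\C$. So our argument does not decide whether the
general septic can be reduced to the trinomial $X^7 + aX^2 + b$.
\end{Example}

\end{document}
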